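\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TL}{\mathbb T_L}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\vep}{\varepsilon}
\newcommand{\vfi}{\varphi}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[Polynomial relaxation for the KPZ equation]{Long time behaviour of the KPZ equation on a large torus: polynomial relaxation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

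\begin{abstract}
We consider the Kardar--Parisi--Zhang equation on a $d$-dimensional torus of side $L$, driven by a noise which is white in time and has finite range in space. For every dimension and every strength of the noise, we prove that solutions forget their initial data exponentially fast, on a time scale which lies between $L^{4/3}$ and $L^{d+4/3}$ up to logarithms. In particular, the dynamic exponent is finite. We deduce a polynomial lower bound on the Lyapunov gap of the stochastic heat equation, and an exponential turnpike estimate for directed polymers on a cylinder. The main step holds for convex Hamiltonians with bounded Hessian, and bounds the relaxation time in terms of the volume of the torus and the roughness of the solution.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with the time that a randomly forced Hamilton--Jacobi equation needs to reach its stationary regime in a large domain. The equation is
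\begin{equation}\label{HJ}
\begin{cases}
\partial_tu-\Delta u+H(Du)=\partial_tW&\text{in }(0,\infty)\times\TL,\\
u(0)=\vfi&\text{in }\TL,
\end{cases}
\end{equation}
where $\TL=\R^d/L\Z^d$, $d\ge1$, and $W$ is Brownian in time with correlation length of order one in space. When $H(p)=|p|^2$, the function $-u$ is the height of a growing interface in the model of Kardar, Parisi and Zhang \cite{KPZ}, and $e^{-u}$ solves the stochastic heat equation.

Equation \eqref{HJ} comes from a control problem in a frozen random environment. Formally,
\begin{equation}\label{control}
u(t,x)=\inf_a\mathsf E\Big\{\int_0^t\big[H^*(a_r)+\partial_tW(t-r,X_r)\big]dr+\vfi(X_t)\Big\},
\end{equation}
where $dX_r=-a_r\,dr+\sqrt2\,d\mathsf B_r$, $X_0=x$, and $H^*$ is the Legendre transform of $H$. For quadratic $H$, the optimal process is the directed polymer. Loss of memory for $u$ then amounts to a \emph{turnpike property}: far from both ends of the time interval, the law of the optimal process hardly depends on the data at the ends.

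For a fixed torus this is well understood. Sinai \cite{Si} proved that there is a unique stationary solution and that it attracts all others. The theory was extended in \cite{EKMS,IK,GIKP,DS}, and exponential rates are proved in \cite{Ro,GK}. Rates for zero or small viscosity are the subject of \cite{Bo,IKZ,KZZ}. For non-compact domains we refer to \cite{BK,BL,Li}.

Much less is known about the dependence on $L$. The scaling hypothesis of Family and Vicsek \cite{FV} states that the interface has width $L^\alpha$ and relaxes in a time $L^z$, where $z$ is called the dynamic exponent. One expects $z=3/2$ if $d=1$, and $z\le2$ in general. Rigorous results rely on special one-dimensional structures. For space-time white noise on the circle the invariant measure is explicit; this gives a spectral gap \cite{GP} and sharp variance bounds on large tori \cite{DGK}, see also the survey \cite{GK2}. For the totally asymmetric exclusion process on the circle, the mixing time is of order $L^{3/2}$ \cite{SS}.

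Without such a structure, the available proofs use a Doeblin-type minorization, or wait until the noise is small on the whole torus. The first method loses a factor which is exponential in the oscillation of $u$, and the second a factor which is exponential in the volume. As far as we know, it was not known whether the relaxation time is bounded by any power of $L$ when $d\ge2$ and the noise has arbitrary strength.

We show that it is. For $H(p)=|p|^2$, we prove that solutions $u_1,u_2$ with the same noise satisfy
\begin{equation}\label{goal}
\E\sup_{\vfi_1,\vfi_2}\osc\,(u_1-u_2)(t)\le L^3e^{-t/\tau_L},\qquad \tau_L=C\,L^{d+\frac43}(\log L)^{\frac23}.
\end{equation}
Together with a simple lower bound, this gives $\frac43\le z\le d+\frac43$. We do not obtain the conjectured value of $z$.

Our strategy is the one by which Ersland, Jakobsen and Porretta \cite{EJP}, building on \cite{Po}, proved the turnpike property for mean field games with fractional diffusion. Decay is measured in an oscillation seminorm, in duality with a Fokker--Planck equation. The convexity argument of Lasry and Lions \cite{LL} bounds a space-time Dirichlet energy, weighted by the Fokker--Planck solution. A short time regularizing effect converts this energy into the norm that is needed. Finally one gains a factor $\frac12$ on a time window, and iterates.

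In \cite{EJP}, the decay of the linear drift-diffusion equation is supplied by a confining drift. Here this decay is the very thing to be proved, and it has to come from the noise. The new step is to \emph{feed the linearized solution back into the noise}. Let $h$ solve \eqref{HJ} linearized at $u$, with $0\le h\le1$. Let $u'$ be the solution with forcing $\partial_tW-\vep h$, and let $h'$ solve the equation linearized at $u'$, with $h'(0)=h(0)$. The convexity of $H$ implies
\begin{equation}\label{ideal}
h(t,x)\le\frac{u(t,x)-u'(t,x)}{\vep t}\le h'(t,x).
\end{equation}
If $u(T)$ and $u'(T)$ oscillate by at most $K$, it follows that
\[
\max h(T)\le\min h'(T)+\frac{2K}{\vep T}.
\]
On the other hand, the perturbation is adapted, so $h$ and $h'$ have almost the same law when $\vep^2L^dT$ is small. Therefore $\osc h(T)$ is small once $T\gg L^dK^2$. In fact we may only shift the noise by a local average of $h$, and the Lasry--Lions estimate controls the resulting error.

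Some further ideas are borrowed. Combining convexity with a Gaussian shift goes back to Aizenman and Wehr \cite{AW}. In terms of exponents, the bound $L^dK^2$ reads $z\le d+2\alpha$. This is formally the inequality of \cite{WA} for directed polymers, where $1/z$ is the wandering exponent and no relaxation time is involved. Adapted shifts of the noise are a common tool in the ergodic theory of stochastic PDEs, see \cite{HM}. We use the Fokker--Planck equation as in the adjoint method of Evans \cite{Ev}, and Lemma \ref{average} relies on the coupling of \cite{ATW}. Our bound on $K$ follows from shear invariance and concentration, like the bound $3/4$ on the wandering exponent in \cite{NP,Me}.

The results are stated in Section \ref{sec:main}. Section \ref{sec:HJ} contains the facts that we need on \eqref{HJ}, and Section \ref{sec:FP} those on the dual equation. The main argument is in Section \ref{sec:exp}. The oscillation and Lipschitz bounds are proved in the Appendix.

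\subsection*{Notation}
We write $\osc f=\max f-\min f$, the extrema being taken over $\TL$. The symbols $\PP$ and $\E$ refer to the noise, and $\|Y\|_k=(\E|Y|^k)^{1/k}$. The symbol $\mathsf E$ refers to an auxiliary Brownian motion or bridge, the noise being frozen. Constants $c,C>0$ may change from line to line and never depend on $L$.

\section{Assumptions and main result}\label{sec:main}

Throughout the paper $L\ge4$, and $\xi$ is a space-time white noise on $\R\times\TL$. We assume the following on the forcing.
\begin{description}
\item[(W)] (Finite range noise) There are $\beta>0$ and $0\le\varrho\in C^\infty(\R^d)$, supported in the unit ball and with $\int\varrho=1$, such that
\[
W(t,x)-W(s,x)=\beta\int_s^t\!\!\int_{\TL}\varrho(x-y)\,\xi(dr,dy).
\]
\end{description}
Here $\varrho$ is viewed as a function on $\TL$. No smallness is required of $\beta$. For the Hamiltonian we use two conditions, the second being a special case of the first.
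\begin{description}
\item[(H1)] (Convexity) $H\in C^\infty(\R^d)$ and $0\le H_{pp}\le\Lambda I_d$ for some $\Lambda\ge1$.
\item[(H2)] (KPZ equation) $H(p)=|p|^2$.
\end{description}

For $s<t$, the memory that the equation keeps of its data is measured by
\[
\cD(s,t):=\sup\osc\,(u_1-u_2)(t),
\]
where the supremum is over all pairs of solutions on $[s,t]$ with the same forcing $W$. The relaxation time is
\[
t_{\rm rel}(L):=\inf\{t\ge1:\ \E\,\cD(0,t)\le1\}.
\]
Our main result is the following.

\begin{thm}\label{main}
Assume {\rm(W)} and {\rm(H2)}. There are $L_0,c,C>0$, depending only on $d,\beta,\varrho$, such that the following holds for $L\ge L_0$, with $\tau_L=C\,L^{d+4/3}(\log L)^{2/3}$.

\smallskip\noindent
(a) If $u_1,u_2$ solve \eqref{HJ} with data $\vfi_1,\vfi_2\in C(\TL)$, then
\[
\E\osc\,(u_1-u_2)(t)\le2e^{-t/\tau_L}\osc\,(\vfi_1-\vfi_2)\qquad\forall t\ge0.
\]
(b) For every $t\ge1$ we have $\E\,\cD(0,t)\le L^3e^{-t/\tau_L}$.

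\smallskip\noindent
(c) We have
\[
c\,L^{\frac43}(\log L)^{-\frac13}\le t_{\rm rel}(L)\le3C\,L^{d+\frac43}(\log L)^{\frac53}.
\]
\end{thm}

To state the consequences, let $Z_{s,t}(y,x)$ be the fundamental solution of the stochastic heat equation, see \eqref{HC} below. The directed polymer on $[0,T]$ with boundary costs $\vfi,\psi\in C(\TL)$ has, at time $t$, the probability density
\[
m^{\vfi,\psi}_T(t,x)\ \propto\ \int_{\TL}e^{-\vfi(y)}Z_{0,t}(y,x)\,dy\ \int_{\TL}Z_{t,T}(x,y)e^{-\psi(y)}\,dy.
\]

\begin{corollary}\label{cor}
In the setting of Theorem \ref{main} the following holds.

\smallskip\noindent
(a) (Turnpike) There are a stationary solution $\bar u$, defined modulo functions of time, and a stationary process of probability densities $\bar m$, such that for $1\le t\le T-1$
\[
\E\sup_{\vfi,\psi}\Big\{\osc\,(u-\bar u)(t)+\|m_T^{\vfi,\psi}(t)-\bar m(t)\|_{L^1}\Big\}\le3L^3\big(e^{-t/\tau_L}+e^{-(T-t)/\tau_L}\big),
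\]
where $u$ solves \eqref{HJ}.

\smallskip\noindent
(b) (Lyapunov gap) Let $\sigma_1(t)\ge\sigma_2(t)$ be the two largest singular values of the operator on $L^2(\TL)$ with kernel $Z_{0,t}$. Then, almost surely,
\[
\liminf_{t\to\infty}\frac1t\log\frac{\sigma_1(t)}{\sigma_2(t)}\ge\frac1{\tau_L}.
\]
\end{corollary}

Theorem \ref{main} will follow from an estimate for the linearized equation
\begin{equation}\label{lin}
\partial_th-\Delta h+H_p(Du)\cdot Dh=0.
\end{equation}
This estimate does not use the Hopf--Cole transformation.

\begin{thm}\label{half}
Assume {\rm(W)} and {\rm(H1)}. There is $C_0\ge1$, depending only on $\beta$ and $\Lambda$, with the following property. Let $u$ solve \eqref{HJ} with $\vfi\in C^\infty(\TL)$. Let $t_0\ge0$, $K,B\ge1$ and
\begin{equation}\label{Tlarge}
T\ge C_0\big(L^dK^2+e^{5B}K^3\big).
\end{equation}
Assume that the event
\[
\mathcal A=\big\{\osc u(t_0+T)\le K,\quad|H_p(Du)|\le B\ \text{ in }[t_0,t_0+T]\times\TL\big\}
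\]
has probability at least $\frac{31}{32}$. Then every solution of \eqref{lin} with a deterministic smooth initial datum satisfies
\[
\E\osc h(t_0+T)\le\tfrac12\osc h(0).
\]
\end{thm}

\begin{remark}
The term $L^dK^2$ in \eqref{Tlarge} cannot be improved in general. If $H=0$, $d=1$ and $\vfi=0$, then $u$ is Gaussian and one can take $K=C\sqrt L$ and $B=1$. Theorem \ref{half} then gives the time $CL^2$, which is the relaxation time of the heat equation.

Under (H2) we do not expect the exponent $d+\frac43$ to be optimal. Our bound on $K$ is of order $L^{2/3}$, which is larger than the predicted width. Moreover, we shift the noise on the whole torus, while the polymer may visit only a small part of it. For other Hamiltonians, the analogue of Theorem \ref{main}(a) would require a substitute for Proposition \ref{apriori} below.
\end{remark}

\section{Well-posedness and a priori bounds for the Hamilton--Jacobi equation}\label{sec:HJ}

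\subsection{Pathwise solutions}
Assume (W) and (H1). Almost surely, $W$ is continuous in time with values in $C^\infty(\TL)$. For any such path and any initial time $s$, set $\widetilde W=W-W(s)$. We say that $u$ is a solution if $w=u-\widetilde W$ is a classical solution of
\[
\partial_tw-\Delta w+H(Dw+D\widetilde W)=\Delta\widetilde W.
\]
This semilinear problem is locally well posed for smooth data. We differentiate it in $x$ and use $|H_p(p)|\le C(1+|p|)$. The maximum principle gives
\begin{equation}\label{bern}
\|Dw(t)\|_\infty\le\|Dw(s)\|_\infty+C\int_s^t\|\widetilde W(r)\|_{C^3}\big(1+\|Du(r)\|_\infty\big)\,dr,
\end{equation}
so the solution is global. It is smooth in $x$, and it is a continuous and non-anticipating function of $W$. It is differentiable with respect to the initial datum, and the derivative solves \eqref{lin}.

By the comparison principle, $\osc\,(u_1-u_2)(t)$ and $\osc h(t)$ are nonincreasing in time. Solutions with continuous data are obtained by uniform approximation.

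\subsection{The quadratic case}
Under (H2), the function $e^{-u}$ solves a linear equation. Its fundamental solution $Z_{s,t}$ is positive and smooth on $\TL\times\TL$, and
\begin{equation}\label{HC}
e^{-u(t,x)}=\int_{\TL}e^{-u(s,y)}Z_{s,t}(y,x)\,dy.
\end{equation}
When $W=0$, the kernel $Z_{s,s+\tau}$ is the heat kernel of $\TL$, which we denote by $Z^0_\tau$.

\begin{lemma}\label{cross}
We have $\cD(s,t)\le\cD(s',t')$ whenever $[s',t']\subset[s,t]$. Moreover,
\[
\cD(s,t)=\sup_{x,x',y,y'}\log\frac{Z_{s,t}(y,x)\,Z_{s,t}(y',x')}{Z_{s,t}(y,x')\,Z_{s,t}(y',x)}.
\]
\end{lemma}

\begin{proof}
The first claim follows from the comparison principle. By \eqref{HC}, the number $u(t,x')-u(t,x)$ lies between the minimum and the maximum over $y$ of $\log[Z_{s,t}(y,x)/Z_{s,t}(y,x')]$. Both values are approached when $e^{-u(s)}$ concentrates at a point. This gives the second claim.
\end{proof}

The next two results are proved in Appendix \ref{app}. From now on we set
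\[
k:=\lceil\log L\rceil+2d,\qquad N:=\sqrt k.
\]

\begin{proposition}[Kernel bounds]\label{kernel}
Assume {\rm(W)} and {\rm(H2)}, and let $L$ be large.

\smallskip\noindent
(a) For $0<\tau\le(L^2/N)^{2/3}$ there is a real number $f(\tau)$ such that
\[
\cE(s,\tau):=\sup_{x,y}\Big|\log\frac{Z_{s,s+\tau}(y,x)}{Z^0_\tau(y,x)}-f(\tau)\Big|
\]
satisfies $\|\cE(s,\tau)\|_k\le C(1+N\sqrt\tau)$.

\smallskip\noindent
(b) There is a random variable $Q(s)\ge0$, depending on the noise in $[s,s+1]$, such that $\|Q(s)\|_k\le CN$ and, for $i=1,\dots,d$ and all $x,y$,
\[
-\partial^2_{x_i}\log Z_{s,s+1}(y,x)\le Q(s),\qquad-\partial^2_{y_i}\log Z_{s,s+1}(y,x)\le Q(s).
\]
\end{proposition}

\begin{proposition}[Oscillation and Lipschitz bounds]\label{apriori}
Assume {\rm(W)} and {\rm(H2)}. There is $C_1\ge1$ such that, for $L$ large and $L^{4/3}\le T\le L^{d+2}$, the following holds with probability at least $\frac{31}{32}$. Every solution $u$ on $[0,2T]$ satisfies
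\[
\osc u(2T)\le C_1L^{\frac23}(\log L)^{\frac13},\qquad\sup_{T\le t\le2T}\|Du(t)\|_\infty\le C_1\sqrt{\log L}.
\]
\end{proposition}

\section{Duality with the Fokker--Planck equation}\label{sec:FP}

The noise plays no role in this section. By a \emph{drift} we mean a vector field $b$ on $[0,T]\times\TL$ which is continuous together with its space derivatives. We set
\[
\cL_b:=\partial_t-\Delta+b\cdot D.
\]
Given $(t,x)$, let $X$ solve
\begin{equation}\label{sde}
dX_r=-b(t-r,X_r)\,dr+\sqrt2\,d\mathsf B_r,\qquad X_0=x,
\end{equation}
and let $m_b^{t,x}(s)$ be the law of $X_{t-s}$, for $0\le s\le t$. These probability measures solve the Fokker--Planck equation
\[
-\partial_sm-\Delta m-{\rm div}(b\,m)=0,\qquad m(t)=\delta_x.
\]
For a function $F(s,y)$ we use the short notation
\[
\iint F\,dm_b^{t,x}:=\int_0^t\!\!\int_{\TL}F(s,y)\,m_b^{t,x}(s,dy)\,ds.
\]
It\^o's formula gives, for every $w\in C^{1,2}$, the duality formula
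\begin{equation}\label{dual}
w(t,x)=\int_{\TL}w(0)\,dm_b^{t,x}(0)+\iint\cL_bw\,dm_b^{t,x}.
\end{equation}

The next lemma says that a solution with small Dirichlet energy is close to its local averages. We will need to measure the energy along a second drift.

\begin{lemma}\label{average}
Let $b,\tilde b$ be drifts bounded by $B\ge1$, and let $\cL_bh=0$ with $0\le h\le1$. Then, for all $(t,x)\in[0,T]\times\TL$,
\[
\iint|\varrho*h-h|\,dm_{\tilde b}^{t,x}\le1+e^{\frac{9B}4}\Big(12\,T\iint|Dh|^2\,dm_{\tilde b}^{t,x}\Big)^{\frac12}.
\]
\end{lemma}

\begin{proof}
Set $\theta=1/B$. The times $s\le\theta$ contribute at most $1$ to the left-hand side. Fix $s\in[\theta,t]$ and $y,z$ with $|z-y|\le1$. Let $X$ solve \eqref{sde} with drift $\tilde b$, starting from $(s,y)$, and put
\[
Y_r=X_r+(1-r/\theta)(z-y),\qquad0\le r\le\theta.
\]
Then $Y_0=z$, $Y_\theta=X_\theta$, and
\[
dY_r=-b(s-r,Y_r)\,dr+\sqrt2\,(d\mathsf B_r+a_r\,dr),
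\]
where $a$ is adapted and $\sqrt2\,|a_r|\le2B+1/\theta=3B$. By Girsanov's theorem there is a probability density $M$, with $\mathsf EM^2\le e^{9B/2}$, under which $Y$ solves \eqref{sde} with drift $b$. Hence $h(s,z)=\mathsf E[M\,h(s-\theta,X_\theta)]$, and
\[
|h(s,z)-h(s,y)|^2\le e^{\frac{9B}2}\,\mathsf E\,|h(s-\theta,X_\theta)-h(s,y)|^2.
\]
By It\^o's formula,
\[
d\,h(s-r,X_r)=(b-\tilde b)\cdot Dh\,dr+\sqrt2\,Dh\cdot d\mathsf B_r.
\]
So the last expectation is at most $(8B^2\theta+4)\,\mathsf E\int_0^\theta|Dh(s-r,X_r)|^2dr$, and $8B^2\theta+4\le12B$. Averaging in $z$ against $\varrho(y-z)$, we obtain
\[
|\varrho*h-h|^2(s,y)\le12B\,e^{\frac{9B}2}\int_{s-\theta}^s\int_{\TL}|Dh(r)|^2\,dm^{s,y}_{\tilde b}(r)\,dr.
\]
We integrate this inequality against $m^{t,x}_{\tilde b}(s,dy)$ and use the Markov property. Then we integrate over $s\in[\theta,t]$. Since $B\theta=1$, we get
\[
\int_\theta^t\!\!\int_{\TL}|\varrho*h-h|^2\,dm^{t,x}_{\tilde b}(s)\,ds\le12\,e^{\frac{9B}2}\iint|Dh|^2\,dm_{\tilde b}^{t,x}.
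\]
The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\section{The exponential estimate with polynomial rate}\label{sec:exp}

We first prove a pathwise version of \eqref{ideal} in which $h$ is replaced, in the forcing, by $\varrho*h$. We then deduce Theorem \ref{half}, and finally Theorem \ref{main}.

\subsection{Decay estimates for the linearized equation}\label{sub:lin}
Assume (H1). Fix a path $W$ and two numbers $T,S\ge1$, and set $\vep=S/T$. Let $u$ be a solution of \eqref{HJ} on $[0,T]$, and let $h$ be a solution of \eqref{lin} with $0\le h\le1$, both with smooth data. Define
\begin{equation}\label{shift}
g=\varrho*h\in[0,1],\qquad W'(t)=W(t)-\vep\int_0^tg(s)\,ds.
\end{equation}
Let $u'$ be the solution with forcing $W'$ and $u'(0)=u(0)$. We set
\[
b=H_p(Du),\qquad b'=H_p(Du'),\qquad v=u-u',
\]
and we let $h'$ solve $\cL_{b'}h'=0$ with $h'(0)=h(0)$.

The function $v$ is of class $C^{1,2}$, vanishes at $t=0$, and solves
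\[
\partial_tv-\Delta v+H(Du)-H(Du')=\vep g.
\]
By convexity of $H$,
\begin{equation}\label{two}
\cL_bv\ge\vep g,\qquad\cL_{b'}v=\vep g-\cR,
\end{equation}
where
\begin{equation}\label{breg}
\cR:=H(Du)-H(Du')-H_p(Du')\cdot Dv\ge\frac1{2\Lambda}|b-b'|^2.
\end{equation}
The last inequality holds for every convex function with a $\Lambda$-Lipschitz gradient. From \eqref{two} we also get $v\ge0$. We start with the estimate of Lasry--Lions type.

\begin{lemma}\label{energy}
For all $(t,x)\in[0,T]\times\TL$,
\[
\iint|Dh|^2\,dm_b^{t,x}\le\frac12,\qquad\iint|Dh|^2\,dm_{b'}^{t,x}\le1+2\Lambda S.
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{dual}, since $\cL_b(h^2)=-2|Dh|^2$. For the second, note that $\cL_{b'}h=(b'-b)\cdot Dh$. Hence, by \eqref{breg},
\[
\cL_{b'}(h^2)=2h\,(b'-b)\cdot Dh-2|Dh|^2\le2\Lambda\cR-|Dh|^2.
\]
By \eqref{two}, the function $w=h^2+2\Lambda v$ satisfies $\cL_{b'}w\le2\Lambda\vep-|Dh|^2$. Since $w\ge0$ and $w(0)\le1$, the claim follows from \eqref{dual}.
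\end{proof}

\begin{proposition}\label{sandwich}
Assume that $|b|,|b'|\le B$ on $[0,T]\times\TL$, with $B\ge1$. Let $0<\delta\le\frac1{2\Lambda}$ and
\[
\eta:=7\,e^{\frac{9B}4}\Big(\frac{\Lambda S^3}T\Big)^{\frac12}.
\]
Then
\[
\max h(T)\le\min h'(T)+\frac{\osc u(T)+\osc u'(T)+2\delta}S+\Lambda\delta+\frac{2\eta}\delta.
\]
\end{proposition}

\begin{proof}
Both energies in Lemma \ref{energy} are at most $3\Lambda S$. So Lemma \ref{average} gives, for all $(t,x)$,
\begin{equation}\label{err}
\vep\iint|g-h|\,dm^{t,x}_b\le\eta,\qquad\vep\iint|g-h|\,dm^{t,x}_{b'}\le\eta.
\end{equation}
Let $\Psi(r)=\delta r+\Lambda\delta^2r^2$. On $[0,1]$ we have $0\le\Psi'\le2\delta$ and $\Psi''=2\Lambda\delta^2$. We compare $h$ and $h'$ with
\[
q(t,x):=\frac{v(t,x)+\Psi(h(t,x))+\eta}{\delta+\vep t}.
\]

\emph{Step 1 (Lower bound).} By \eqref{two} we have $\cL_b(v-\vep th)\ge\vep(g-h)$. Then \eqref{dual} and \eqref{err} give $v\ge\vep th-\eta$. Since $\Psi(h)\ge\delta h$, we obtain
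\begin{equation}\label{low}
q\ge h\qquad\text{in }[0,T]\times\TL.
\end{equation}

\emph{Step 2 (Upper bound).} Young's inequality and \eqref{breg} give
\[
\cL_{b'}\Psi(h)\le2\delta\,|b-b'|\,|Dh|-2\Lambda\delta^2|Dh|^2\le\frac{|b-b'|^2}{2\Lambda}\le\cR.
\]
By \eqref{two} it follows that $\cL_{b'}(v+\Psi(h))\le\vep g$. Using \eqref{low}, we get
\[
\cL_{b'}q\le\frac{\vep(g-q)}{\delta+\vep t}\le\frac{\vep(g-h)}{\delta+\vep t}\le\frac\vep\delta\,|g-h|.
\]
Moreover $q(0)\le h'(0)+\Lambda\delta+\eta/\delta$. We apply \eqref{dual} to $q-h'$ with the drift $b'$, and we use \eqref{err}. This yields
\begin{equation}\label{up}
q(T)\le h'(T)+\Lambda\delta+\frac{2\eta}\delta\qquad\text{in }\TL.
\end{equation}

\emph{Step 3.} By \eqref{low}, $\max h(T)\le\min q(T)+\osc q(T)$. The first term is estimated by \eqref{up}. The second is at most $(\osc u(T)+\osc u'(T)+2\delta)/S$, by the definition of $q$.
\end{proof}

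We now use that the shift \eqref{shift} changes the law of the noise very little.

\begin{proof}[Proof of Theorem \ref{half}]
Since \eqref{lin} is linear and preserves constants, we may assume that $\min h(0)=0$ and $\max h(0)=1$. Then $0\le h\le1$. Set
\[
t_1=t_0+T,\qquad S=48K,\qquad\vep=\frac ST,\qquad\delta=\frac1{16\Lambda},
\]
and define the shifted noise
\[
\xi'(dt,dy)=\xi(dt,dy)-\frac\vep\beta\,h(t,y)\,\mathbf 1_{[t_0,t_1]}(t)\,dt\,dy.
\]
Let $u',h',\mathcal A'$ be obtained from $\xi'$ in the same way as $u,h,\mathcal A$ are obtained from $\xi$, with the same initial data. Then $(u',h')=(u,h)$ on $[0,t_0]$. On $[t_0,t_1]$ we are in the situation \eqref{shift}, after a translation of time.

\emph{Step 1 (The two laws are close).} The process $h$ is continuous, adapted and bounded. By Girsanov's theorem there is a probability $\mathbb Q$ under which $\xi'$ is a white noise, and
\[
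\E\log\frac{d\PP}{d\mathbb Q}=\frac{\vep^2}{2\beta^2}\,\E\int_{t_0}^{t_1}\!\!\int_{\TL}h^2\le\frac{S^2L^d}{2\beta^2T}.
\]
Let $\Phi$ be a measurable function of the noise with values in $[0,1]$. Since $\E\Phi(\xi)=\E_{\mathbb Q}\Phi(\xi')$, Pinsker's inequality gives
\begin{equation}\label{tv}
|\E\Phi(\xi')-\E\Phi(\xi)|\le\frac S{2\beta}\Big(\frac{L^d}T\Big)^{\frac12}\le\frac1{16},
\end{equation}
provided $C_0$ is large in \eqref{Tlarge}. In particular,
\[
\PP\big((\mathcal A\cap\mathcal A')^c\big)\le\frac2{32}+\frac1{16}=\frac18,\qquad\E\min h'(t_1)\le\E\min h(t_1)+\frac1{16}.
\]

\emph{Step 2 (Conclusion).} On $\mathcal A\cap\mathcal A'$ we apply Proposition \ref{sandwich}. We have $(2K+2\delta)/S\le\frac1{16}$ and $\Lambda\delta=\frac1{16}$. Since $T\ge C_0e^{5B}K^3$, we also have $2\eta/\delta\le\frac1{16}$ for $C_0$ large. Therefore
\[
\max h(t_1)\le\min h'(t_1)+\frac3{16}\qquad\text{on }\mathcal A\cap\mathcal A'.
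\]
On the complement, $\max h(t_1)\le\min h'(t_1)+1$. Taking expectations,
\[
\E\max h(t_1)\le\E\min h(t_1)+\frac1{16}+\frac3{16}+\frac18.
\]
Thus $\E\osc h(t_1)\le\frac38\le\frac12$.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1 (Iteration).} Assumption (H1) holds with $\Lambda=2$. With $C_1$ as in Proposition \ref{apriori}, let
\[
K=C_1L^{\frac23}(\log L)^{\frac13},\qquad B=2C_1\sqrt{\log L},\qquad T=2C_0L^dK^2.
\]
For $L$ large we have $e^{5B}K\le L^d$, so \eqref{Tlarge} holds. We also have $L^{4/3}\le T\le L^{d+2}$. By Proposition \ref{apriori}, Theorem \ref{half} applies with $t_0=T$, for every smooth initial datum.

The noise after time $2jT$ is independent of $(u,h)(2jT)$. We can therefore apply Theorem \ref{half} conditionally on each interval $[2jT,2(j+1)T]$. Since $\osc h$ is nonincreasing, we obtain for all deterministic smooth data
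\begin{equation}\label{decay}
\E\osc h(t)\le2\cdot2^{-t/(2T)}\osc h(0)\qquad\forall t\ge0.
\end{equation}
We set $\tau_L=2(d+1)T/\log2$, which has the required form.

\emph{Step 2 (Proof of (a)).} By approximation we may take $\vfi_1,\vfi_2$ smooth. Let $u^\theta$ be the solution with datum $\theta\vfi_1+(1-\theta)\vfi_2$. Then $h^\theta=\partial_\theta u^\theta$ solves the equation linearized at $u^\theta$, with datum $\vfi_1-\vfi_2$. Since $u_1-u_2=\int_0^1h^\theta d\theta$, part (a) follows from \eqref{decay}.

\emph{Step 3 (Proof of (b)).} Let $A_t(y,x)=-\log Z_{0,t}(y,x)$. For fixed $y$, this function solves \eqref{HJ} for $t\ge1$, and $\partial_{y_i}A_t(y,\cdot)$ solves the corresponding linearized equation. Define
\[
\omega_t(y)=\sum_{i=1}^d\osc\,\partial_{y_i}A_t(y,\cdot).
\]
By Proposition \ref{kernel}(b) and periodicity, $|\partial_{y_i}A_1|\le L\,Q(0)$. Hence
\[
\omega_t\le\omega_1\le2dL\,Q(0)\qquad\forall t\ge1.
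\]
We apply \eqref{decay} from time $1$, conditionally on the noise in $[0,1]$. Since $k\ge d+1$, we get
\[
\E\,\omega_t(y)^{d+1}\le\E\big[(2dL\,Q(0))^d\,\omega_t(y)\big]\le C(LN)^{d+1}\,2^{-t/(2T)}.
\]
By Lemma \ref{cross}, $\cD(0,t)$ is the supremum over $x,x'$ of the oscillation of $y\mapsto A_t(y,x)-A_t(y,x')$. The gradient of each of these functions is bounded by $\omega_t(y)$. Morrey's inequality then gives
\[
\cD(0,t)\le CL\Big(L^{-d}\int_{\TL}\omega_t(y)^{d+1}dy\Big)^{\frac1{d+1}}.
\]
It follows that $\E\,\cD(0,t)\le CL^2Ne^{-t/\tau_L}$, which proves (b) for $L$ large.

\emph{Step 4 (Proof of (c)).} By (b), $t_{\rm rel}(L)\le3\tau_L\log L$. For the lower bound we take $x=y=0$ and $x'=y'=\frac L2e_1$ in Lemma \ref{cross}. For $t\le L^2$, the formula for the heat kernel gives
\[
Z^0_t(0,\tfrac L2e_1)\le Ce^{-L^2/(16t)}\,Z^0_t(0,0).
\]
Therefore, for $t\le(L^2/N)^{2/3}$,
\[
\cD(0,t)\ge\frac{L^2}{8t}-C-4\,\cE(0,t).
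\]
We choose $t=\gamma(L^2/N)^{2/3}$ with $\gamma\in(0,1)$. Proposition \ref{kernel}(a) yields
\[
\E\,\cD(0,t)\ge\Big(\frac1{8\gamma}-C\Big)(NL)^{\frac23}.
\]
This exceeds $1$ if $\gamma$ is small. Since $\cD(0,t)$ is nonincreasing in $t$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) By Theorem \ref{main}(b) and monotonicity, $\cD(s,t)\to0$ almost surely as $s\to-\infty$, and also as $t\to\infty$. The formula in Lemma \ref{cross} is symmetric in the two variables of $Z_{s,t}$, so $\cD$ controls the adjoint kernel in the same way. Hence the limits
\[
\bar u(t,x)=-\lim_{s\to-\infty}\log\int_{\TL}Z_{s,t}(y,x)\,dy,\qquad\bar v(t,x)=-\lim_{s\to\infty}\log\int_{\TL}Z_{t,s}(x,y)\,dy
\]
exist, uniformly in $x$, modulo constants. They are stationary, and they are propagated by $Z$ and by its adjoint respectively. Let $\bar m(t)$ be the probability density proportional to $e^{-\bar u(t)-\bar v(t)}$. For all $\vfi,\psi$ we then have
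\[
\osc\,(u-\bar u)(t)\le\cD(0,t),\qquad\osc\,\log\frac{m_T^{\vfi,\psi}(t)}{\bar m(t)}\le\cD(0,t)+\cD(t,T).
\]
If two probability densities satisfy $\osc\log(m/\bar m)\le a$, then $m\ge e^{-a}\bar m$, and so $\|m-\bar m\|_{L^1}\le2a$. The claim follows from Theorem \ref{main}(b).

(b) Let $R(y,x)=Z_{0,t}(y,0)Z_{0,t}(0,x)/Z_{0,t}(0,0)$. This is a positive kernel of rank one. By Lemma \ref{cross}, $|\log(Z_{0,t}/R)|\le\cD:=\cD(0,t)$. In terms of operator norms, this gives
\[
\sigma_1(t)\ge e^{-\cD}\|R\|,\qquad\sigma_2(t)\le\|Z_{0,t}-R\|\le(e^{\cD}-1)\|R\|.
\]
By Theorem \ref{main}(b), the Borel--Cantelli lemma and monotonicity, we have almost surely $\limsup_{t\to\infty}t^{-1}\log\cD(0,t)\le-1/\tau_L$. The claim follows.
\end{proof}

\appendix
\section{Oscillation and Lipschitz bounds for the KPZ equation}\label{app}

Here we prove Propositions \ref{kernel} and \ref{apriori}. It is convenient to allow more general profiles than $\beta\varrho$. Let $\zeta(r,x)$ be smooth on $[0,\tau]\times\R^d$ and supported in $\{|x|\le1\}$. For $x,y\in\R^d$ set
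\[
X_r=y+\frac r\tau(x-y)+\sqrt2\,\mathsf b_r,\qquad\cH^\zeta(y,x)=\int_0^\tau\!\!\int_{\TL}\zeta(r,X_r-z)\,\xi(dr,dz),
\]
where $\mathsf b$ is a standard Brownian bridge on $[0,\tau]$. Define
\begin{equation}\label{FK}
F^\zeta(y,x)=\log\mathsf E\,e^{-\cH^\zeta(y,x)},\qquad Z^\zeta(y,x)=\sum_{n\in\Z^d}\frac{e^{-|x-y-Ln|^2/(4\tau)}}{(4\pi\tau)^{d/2}}\,e^{F^\zeta(y+Ln,x)}.
\end{equation}
These random fields have smooth versions and can be differentiated under $\mathsf E$, because for each bridge $\cH^\zeta$ and its derivatives are Gaussian with bounded variances. The Feynman--Kac formula states that $Z_{0,\tau}=Z^{\beta\varrho}$, see \cite{BC}. The kernel of the It\^o equation differs from this one by a deterministic factor.

We also use Gaussian concentration \cite{Le} in the following form. If a function $Y$ of $\xi$ is $\ell$-Lipschitz with respect to shifts in $L^2(dr\,dz)$, then $\|Y-\E Y\|_j\le C\ell\sqrt j$ for all $j\ge1$.

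\begin{lemma}\label{conc}
Let $0<\tau\le L^2$, and assume that $|\zeta|+|D\zeta|\le C_\zeta$. There is a number $f\in[0,C\tau]$ such that
\[
\Big\|\sup_{x,y}\Big|\log\frac{Z^\zeta(y,x)}{Z^0_\tau(y,x)}-f\Big|\,\Big\|_k\le C\Big(1+N\sqrt\tau+\frac{N^2\tau^2}{L^2}\Big),
\]
where $C$ depends only on $d$ and $C_\zeta$.
\end{lemma}

\begin{proof}
We drop the superscript $\zeta$.

\emph{Step 1 (Fixed endpoints).} The law of $\xi$ is invariant under deterministic, time-dependent translations of $\TL$. Hence the law of $F(y,x)$ does not depend on $(y,x)$. We let $f$ be its mean. For each bridge, $\cH$ is a centered Gaussian variable with variance at most $C\tau$. So Jensen's inequality gives $0\le f\le C\tau$. Moreover $F$ is $C\sqrt\tau$-Lipschitz in $\xi$, and therefore
\[
\|F(y,x)-f\|_{2k}\le CN\sqrt\tau.
\]
Let $\partial$ be a partial derivative in $x$ or $y$. Jensen's inequality, for the probability measure with density proportional to $e^{-\cH}$, gives
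\[
\pm\partial F\le\log\mathsf E\,e^{-\cH\mp\partial\cH}-F.
\]
The first term on the right has the same form as $F$, with another bounded profile. So it obeys the same bounds, and $\|DF(y,x)\|_{2k}\le C(\tau+N\sqrt\tau)$.

\emph{Step 2 (All endpoints).} Divide $\R^{2d}$ into cubes $I$ of side $\ell=1/(1+\tau)$. By Morrey's inequality with exponent $2d+1$ and H\"older's inequality,
\[
\sup_I|F-f|\le C\Big(\frac1{|I|}\int_I|F-f|^{2k}+\ell^{2k}|DF|^{2k}\Big)^{\frac1{2k}}.
\]
By Step 1, $\|\sup_I|F-f|\|_{2k}\le CN\sqrt\tau$. Define
\[
Y=\sup_{x,y\in\R^d}\frac{|F(y,x)-f|}{1+|x-y|/L}.
\]
By periodicity we may restrict to $x\in[0,L]^d$. For $j\ge1$, at most $C(L/\ell)^{2d}j^d$ cubes meet the region where $x\in[0,L]^d$ and $j\le1+|x-y|/L<j+1$. Hence
\[
\E Y^{2k}\le(CN\sqrt\tau)^{2k}\,(L/\ell)^{2d}\sum_{j\ge1}j^{d-2k}.
\]
Since $L/\ell\le2L^3$ and $k\ge\log L$, we obtain $\|Y\|_{2k}\le CN\sqrt\tau$.

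\emph{Step 3 (Sum over $n$).} Let $z_n=x-y-Ln$, and let $(\pi_n)$ be the probability weights proportional to $e^{-|z_n|^2/(4\tau)}$. Writing $F_n=F(y+Ln,x)$, we have
\[
Z/Z^0_\tau=\sum_n\pi_ne^{F_n}.
\]
Since $\min_n|z_n|\le\sqrt d\,L/2$, we have $\pi_n\le e^{-3|z_n|^2/(16\tau)}$ whenever $|z_n|>\sqrt d\,L$. We use $a|z|\le|z|^2/(8\tau)+2a^2\tau$ and $\tau\le L^2$ to deduce that
\[
\sum_n\pi_ne^{a|z_n|}\le C\exp\big(\sqrt d\,aL+2a^2\tau\big)\qquad\forall a\ge0.
\]
With $a=Y/L$ this gives
\[
\log\sum_n\pi_ne^{\pm(F_n-f)}\le C\Big(1+Y+\frac{\tau Y^2}{L^2}\Big).
\]
The product of the two sums is at least $1$, by the Cauchy--Schwarz inequality. Hence the right-hand side bounds $|\log(Z/Z^0_\tau)-f|$, and we conclude by Step 2.
\end{proof}

\begin{proof}[Proof of Proposition \ref{kernel}]
By stationarity we take $s=0$.

(a) If $\tau\le(L^2/N)^{2/3}$, then $N^2\tau^2/L^2\le N\sqrt\tau$. So (a) is Lemma \ref{conc} with $\zeta=\beta\varrho$.

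(b) Take $\tau=1$ and $\cH=\cH^{\beta\varrho}$. Let $\langle\cdot\rangle$ denote the average over $(n,\mathsf b)$ with the normalized weights appearing in \eqref{FK}. When we differentiate $-\log Z_{0,1}$ twice, we obtain the average of the second derivative of $|x-y-Ln|^2/4+\cH$, minus a variance. Dropping the variance and using Jensen's inequality, we get
\[
-\partial^2_{x_i}\log Z_{0,1}\le\frac12+\langle\partial^2_{x_i}\cH\rangle\le\frac12+\log\big\langle e^{\partial^2_{x_i}\cH}\big\rangle=\frac12+\log\frac{Z^{\zeta_i}}{Z^{\beta\varrho}},
\]
where $\zeta_i(r,\cdot)=\beta(\varrho-r^2\partial_i^2\varrho)$. The derivatives in $y$ are treated in the same way, with $(1-r)^2$ in place of $r^2$. We let $Q(0)$ be the largest of the sup norms of these $2d$ upper bounds. Lemma \ref{conc} gives $\|Q(0)\|_k\le CN$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
Let $r_j=2^{-j}L$ for $0\le j\le J$, where $J$ is such that $1\le r_J<2$. Set $\tau_j=(r_j^2/N)^{2/3}$. Then $\tau_j\le T$ and
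\[
\frac{r_j^2}{\tau_j}=N\sqrt{\tau_j}=(Nr_j)^{\frac23}\ge1.
\]

\emph{Step 1 (The good event).} Fix a grid in $[T,2T]$ which contains both endpoints, has mesh at most $1/N$, and has at most $3NT$ points. By Markov's inequality, a random variable $Y$ satisfies $|Y|\le e^{d+4}\|Y\|_k$ with probability at least $1-L^{-d-4}$. Also, on a unit space-time cube, the supremum of the increments of $W$ and of their space derivatives has Gaussian tails. By Proposition \ref{kernel} and a union bound, the following holds with probability at least $\frac{31}{32}$ when $L$ is large. For all grid points $t$ and all $1\le j\le J$,
\[
\cE(t-\tau_j,\tau_j)\le C(Nr_j)^{\frac23},\qquad Q(t-1)\le CN,\qquad\sup_{t\le s\le t+1}\|W(s)-W(t)\|_{C^3}\le CN.
\]
We work on this event. We fix a grid point $t$ and a solution $u$, and write $U=u(t,\cdot)$.

\emph{Step 2 (Increments at scale $r_j$).} Define
\[
U_j(x)=-\log\int_{\TL}e^{-u(t-\tau_j,y)}Z^0_{\tau_j}(y,x)\,dy.
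\]
Since $e^{-U_j}$ is a positive mixture of Gaussians, $D^2U_j\le I_d/(2\tau_j)$. By \eqref{HC}, $|U-U_j+f(\tau_j)|\le\cE(t-\tau_j,\tau_j)$. Hence, for $e=\pm e_i$ and all $x$,
\[
U(x+2r_je)-2U(x+r_je)+U(x)\le\frac{r_j^2}{2\tau_j}+4\,\cE(t-\tau_j,\tau_j)\le C(Nr_j)^{\frac23}.
\]
In terms of the slopes $p_j=(U(x+r_je)-U(x))/r_j$, this reads
\[
p_j\ge p_{j-1}-CN^{\frac23}r_j^{-\frac13}.
\]
By periodicity $p_0=0$. Summing the geometric series, we find $p_j\ge-CN^{2/3}r_j^{-1/3}$. This holds for all $x$ and for both signs of $e$, so
\begin{equation}\label{incr}
|U(x\pm r_je_i)-U(x)|\le C(Nr_j)^{\frac23}\qquad\forall x\in\TL,\quad1\le j\le J.
\end{equation}

\emph{Step 3 (Bounds at the grid points).} By \eqref{HC} and Proposition \ref{kernel}(b), we have $\partial_i^2U\le Q(t-1)\le CN$. Therefore
\[
U(x\pm r_Je_i)-U(x)\le\pm r_J\,\partial_iU(x)+CN.
\]
Together with \eqref{incr} for $j=J$, this gives $\|DU\|_\infty\le CN$.

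Every number in $[0,L)$ is a sum of distinct $r_j$, $1\le j\le J$, plus a remainder smaller than $2$. So \eqref{incr} and the gradient bound give $\osc U\le C(NL)^{2/3}$. For $t=2T$ this is the first claim, since $N\le C\sqrt{\log L}$.

\emph{Step 4 (Between the grid points).} We apply \eqref{bern} on $[t,t+1/N]$, where $\|\widetilde W\|_{C^3}\le CN$. By Step 3 and Gronwall's lemma, $\|Du\|_\infty\le CN$ on this interval. This proves the second claim.
\end{proof}

\end{document}
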